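\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\AEA}{\mathsf{AE}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Message Complexity of Adaptively Secure\\ Byzantine Agreement over Secure Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known subquadratic protocols for Byzantine agreement against an adaptive adversary rely either on a setup, such as a public-key infrastructure, or on hidden channels, which conceal who is talking to whom. We study the standard model of information-theoretic cryptography, which provides neither. Parties communicate in synchronous rounds over secure channels, and the adversary sees the traffic but not its contents. For $n$ parties and a constant fraction of corruptions, the best upper bound in this model was $O(n^2)$ messages, and to our knowledge there was no superlinear lower bound.

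We show that the right exponent is $3/2$. Every protocol that tolerates $t$ adaptive corruptions sends $\Omega(t^{3/2})$ messages in expectation, even if it uses cryptography and a common reference string. Conversely, we give an unconditionally secure protocol that tolerates $(1/3-\eps)n$ adaptive corruptions with $O(n^{3/2}\sqrt{\log n})$ messages and uses no setup and no erasures.

Finally, we give a second protocol that is also subquadratic in bits. It sends $O(n^{1.8})$ bits at resilience $(1/3-\eps)n$, and its exponent tends to the optimal $3/2$ as the fraction of corruptions tends to zero.
\end{abstract}

\section{Introduction}
In the Byzantine agreement problem~\cite{PSL80}, each of $n$ parties holds a bit, and up to $t$ of them may be corrupted and behave arbitrarily. The honest parties must output the same bit, and if they all have the same input, then they must output that input. Agreement underlies replicated databases, distributed ledgers and secure computation, and its communication cost limits the number of participants that such systems can support.

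For deterministic protocols this cost is well understood. Dolev and Reischuk~\cite{DR85} proved that $\Omega(t^2)$ messages are necessary, and $O(n^2)$ bits suffice for $t<n/3$~\cite{BGP92,CW92}. Randomization brings the cost down to nearly linear against a \emph{static} adversary, which chooses the corrupted parties in advance, e.g.,~\cite{BGH13}. However, an \emph{adaptive} adversary can wait to see which parties matter and then corrupt them. Abraham et al.~\cite{ACD19} showed that $\Omega(t^2)$ messages are again necessary if the adversary can also remove the messages that a party has just sent. We consider the usual adaptive adversary, which cannot remove messages.

\paragraph{Protocols with setup or hidden channels.}
There are two known ways to beat the quadratic bound against this adversary. The first is to assume a setup, such as a trusted public-key infrastructure, with which a few unpredictable parties can prove that they are entitled to speak~\cite{CM19,ACD19}. The second is the protocol of King and Saia~\cite{KS11}, which needs no setup and sends $\tilde O(n^{3/2})$ bits. As pointed out in~\cite{BCDH18}, that protocol assumes \emph{hidden channels}~\cite{CCG15}, so that the adversary does not even learn whether two honest parties have communicated. The protocol depends on this assumption. Each party decides from the replies of $\tilde O(\sqrt n)$ parties that it contacts, and an adversary who sees the traffic can corrupt all of them. The protocol also requires parties to erase their memory.

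\paragraph{Lower bounds without message removal.}
Abraham et al.~\cite{ACD19} investigated whether setup is necessary for subquadratic agreement and proved that it is for protocols in which few parties speak; see also~\cite{Ram23}. Setup is also necessary in asynchronous networks~\cite{BKLL20}. There are lower bounds on the load of a single party when parties must fix in advance whom they listen to~\cite{HKK08,GK24}, and for broadcast with a corrupted majority~\cite{BBCL23}. Recently, Ducros, Loss and Rambaud~\cite{DLR26} proved communication lower bounds against adaptive adversaries that cannot remove messages. As far as we know, these concern channels whose contents the adversary can read.

\paragraph{The secure channels model.}
These results leave open the model in which information-theoretic protocols are usually designed~\cite{BGW88,BCDH18}. Every two parties are joined by a link that authenticates the sender and hides the contents of a message, but not its existence. The parties have private coins and there is no setup. Formally, each round proceeds as follows:
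\begin{enumerate}
\item The adversary may corrupt parties. On corrupting a party, it learns the party's input, past coins and messages, and it controls the party from then on.
\item Every honest party tosses fresh coins and places at most one message on each outgoing link. These messages cannot be changed or removed.
\item The adversary learns the sender, receiver and length of every message, and the contents of the messages addressed to corrupted parties. It may corrupt more parties. It then places arbitrary messages on the unused outgoing links of corrupted parties, and all messages are delivered.
\end{enumerate}
The adversary is computationally unbounded and corrupts at most $t$ parties in total. A protocol has \emph{error} $\delta$ if, for all inputs and adversaries, with probability at least $1-\delta$ the parties that are never corrupted all output the same bit, and this bit is their common input if they have one. Its \emph{message complexity} is the maximum, over inputs and adversaries, of the expected number of messages sent by parties that are honest when they send. Its \emph{bit complexity} is defined in the same way.

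For $t=\Theta(n)$, we know of no earlier protocol in this model with $o(n^2)$ messages, and of no superlinear lower bound. In particular, it was open whether subquadratic agreement against an adaptive adversary is possible with neither setup nor hidden channels.

\subsection{Our Contributions}
We determine the message complexity in this model up to a factor of $O(\sqrt{\log n})$, for every constant fraction of corruptions below $1/3$. There are three results:
\begin{itemize}
\item \textbf{A protocol with few messages}: $O(n^{3/2}\sqrt{\log n})$ messages suffice.
\item \textbf{A protocol with few bits}: $O(n^{1.8})$ bits suffice, and the exponent approaches $3/2$ for small fractions of corruptions.
\item \textbf{A lower bound}: $\Omega(t^{3/2})$ messages are necessary.
\end{itemize}

\subsubsection{Subquadratic Protocols}
We first show that setup, hidden channels and erasures can all be avoided.

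\begin{restatable}{theorem}{thmmsg}\label{thm:msg}
For all constants $\alpha\in(0,1/3)$ and $c>0$, there is a Byzantine agreement protocol in the secure channels model that tolerates $\alpha n$ adaptive corruptions, has error $n^{-c}$, and has message complexity $O(n^{3/2}\sqrt{\log n})$.
\end{restatable}

Some messages in this protocol are long, so it does not improve on the quadratic bound in bits. Our second protocol does. For $\alpha\in(0,1/2)$, let
\[\rho(\alpha)=\frac{\ln\frac{1}{1-\alpha}}{\ln\frac{1-\alpha}{\alpha}}.\]

\begin{restatable}{theorem}{thmbits}\label{thm:bits}
For all constants $\alpha\in(0,1/3)$ and $c,\eta>0$, there is a Byzantine agreement protocol in the secure channels model that tolerates $\alpha n$ adaptive corruptions, has error $n^{-c}$, and has bit complexity $O\big(n^{3/2+\rho(\alpha)/2+\eta}\big)$.
\end{restatable}

The function $\rho$ is increasing, tends to $0$ as $\alpha\to0$, and satisfies $\rho(1/3)<0.585$. Thus $O(n^{1.8})$ bits suffice for every $\alpha<1/3$, and $O(n^{1.53})$ bits suffice for $\alpha=1/10$.

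In both protocols the parties run in polynomial time, given fixed combinatorial objects that are shown to exist by the probabilistic method, as in~\cite{KS11}. We remark that both take a linear number of rounds, whereas the protocol of~\cite{KS11} takes polylogarithmically many.

\subsubsection{A Nearly Matching Lower Bound}
We then show that the exponent $3/2$ cannot be improved, whatever the number of rounds and the length of the messages.

\begin{restatable}{theorem}{thmlb}\label{thm:lb}
Let $16\le t\le n-2$. Every Byzantine agreement protocol in the secure channels model that tolerates $t$ adaptive corruptions with error $\delta$ has message complexity at least $(1-3\delta)\,t^{3/2}/7$.
\end{restatable}

The adversaries in the proof only run copies of the protocol. The bound therefore also holds for computationally secure protocols, and it is unaffected by erasures or a common reference string. For a fixed $\alpha$, the exact exponent of the \emph{bit} complexity remains open; our results place it between $3/2$ and $3/2+\rho(\alpha)/2$.

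\subsection{Overview of our Techniques}
\paragraph{The lower bound.}
Let $t=\Theta(n)$ and suppose that a protocol sends $nD$ messages. Consider an execution with input $1$ in which $t/2$ parties are silent, as in~\cite{DR85}. A typical silent party is sent $O(D)$ messages. In an execution with input $0$, the adversary can therefore afford to forge all of these messages for about $t/D$ victims; a tradeoff of this kind appears in~\cite{AS22} for adversaries that remove messages. A victim now hears from two executions, as in~\cite{FLM86}, and must find out which is real.

Suppose that the victim exchanges messages with fewer than $t/2$ parties of the $0$-execution. Then the adversary can produce the same view when the $1$-execution is the real one. It simulates the $0$-execution and corrupts whoever the victim contacts, as in~\cite{BCDH18,BBCL23}. It never needs to remove a message, because the real messages play the part of the forged ones. Hence each victim costs $\Omega(t)$ messages, so $nD=\Omega(t^2/D)$ and $D=\Omega(\sqrt n)$.

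\paragraph{Alarms.}
Our protocols follow the same tradeoff. We start from almost-everywhere agreement on a bit $v$, after which a few honest parties may hold the wrong bit without knowing it. We then give every party evidence for $v$ that the adversary cannot block, and we make sure that evidence for $1-v$ can be forged for only $O(\sqrt n)$ honest parties. A party that sees evidence for both bits is \emph{alarmed}, and the alarmed parties are few enough that each can write to everyone.

Messages from a fresh random set of senders cannot be blocked, but the adversary could reuse the same corrupted senders against every party. We prevent this by having each alarmed party publish its evidence. Later parties accept only evidence that has small overlap with everything published before. Forged evidence comes from at most a third of the parties, so the Johnson bound~\cite{Joh62} limits how often it can pass this test. Genuine evidence passes whatever the corrupted parties publish, because it is sampled afterwards. The same principle makes Bernoulli sampling robust to adversaries who see the state of a streaming algorithm~\cite{BY20,ABJ22}. To save bits, our second protocol replaces the published evidence by a fixed family of small teams, each of which secretly picks one party to inform.

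\paragraph{Recovery.}
An alarmed party must learn $v$, but honest parties cannot answer every request, since all corrupted parties may claim to be alarmed. Following King and Saia~\cite{KS11}, we attach secret random labels to the requests and answer only one label. They choose this label with a common coin, which they generate using erasures. We instead search for a label that is lightly loaded. The loads could leak the secret labels, so we estimate them from a sample of the requests and answer only requests outside the sample. We also use separate labels for the two bits, in the spirit of the bit-specific committees of~\cite{ACD19}.

\subsection{Notation}
The parties are the elements of $[n]=\{1,\ldots,n\}$. We write $\mathbf 1_S$ for the indicator vector of a set $S$, and $\tilde O$ hides polylogarithmic factors. In our protocols, malformed or untimely messages are treated as absent, items sent on the same link in the same round are concatenated, and names and labels are encoded with a fixed length. An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$, where the constant $c$ can be made as large as we wish. In the upper bounds we assume that $n$ is sufficiently large.

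\section{Upper Bounds}\label{sec:ub}
In this section, we prove Theorems~\ref{thm:msg} and~\ref{thm:bits}. Write $\alpha=1/3-\eps$, fix a constant $0<\gamma\le\eps/12$, and let $\beta=\alpha+\gamma$.

We use two tools. The first is a deterministic protocol of Lewis-Pye for a form of almost-everywhere agreement~\cite{DPPU88}.

\begin{theorem}[Theorem 1 in~\cite{Lew26}]\label{thm:ae}
For every constant $\gamma\in(0,1/3)$, there is a deterministic synchronous protocol $\AEA$, with no setup and a fixed number of rounds, in which the non-faulty parties send $O(n\log n)$ bits and the following holds whenever fewer than $(1/3-\gamma)n$ parties are faulty. There is a bit, called the \emph{value} of the run, such that fewer than $\gamma n$ non-faulty parties output a different bit. Moreover, if fewer than $\gamma n$ non-faulty parties have an input other than $b$, then the value is $b$.
\end{theorem}

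Since $\AEA$ is deterministic, we may apply Theorem~\ref{thm:ae} against an adaptive adversary, taking as faulty any set of at most $\alpha n$ parties that contains those corrupted by the end of the run. The value does not depend on this choice, because $(1-\alpha)n>2\gamma n$.

The second tool is a standard sampler.

\begin{lemma}\label{lem:sampler}
Let $d=\lceil\gamma^{-3}\rceil$. There are lists $\Gamma(1),\ldots,\Gamma(n)\in[n]^d$ such that for every $B\subseteq[n]$, fewer than $\gamma n$ of the lists have more than $(|B|/n+\gamma)d$ entries in $B$.
\end{lemma}
\begin{proof}
Choose all entries independently and uniformly. For a fixed $B$, a list has too many entries in $B$ with probability at most $e^{-2\gamma^2d}$ by Hoeffding's inequality. Hence $\gamma n$ or more lists do so with probability at most $2^ne^{-2\gamma^3dn}\le2^ne^{-2n}$. A union bound over $B$ gives $4^ne^{-2n}<1$.
\end{proof}

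We say that $q$ \emph{polls} a variable when the parties in $\Gamma(q)$ send their values of it to $q$, who counts them with multiplicity. It takes one round and at most $dn$ messages for all parties to poll a variable.

\subsection{From Alarms to Agreement}
Both protocols begin by running $\AEA$ on the inputs. Let $v$ be the value of this run and let $v_q$ be the output of party $q$. At any later time, we call $q$ \emph{good} if it is honest and $v_q=v$, and \emph{bad} otherwise. The set of bad parties only grows, and its size is at most $\beta n\le n/3$. The parties next run a protocol of the following kind.

\begin{definition}[Alarm Protocol]\label{def:alarm}
An \emph{$m$-alarm protocol} gives each party $p$ a set $A_p\subseteq\{0,1\}$. We call $p$ \emph{alarmed} if $A_p=\{0,1\}$. Among the parties that are honest at the end of the alarm protocol,
\begin{enumerate}
\item with high probability, every party $p$ has $v\in A_p$, and
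\item in every execution, at most $m$ parties are alarmed.
\end{enumerate}
\end{definition}

A party with $A_p=\{b\}$ outputs $b$, and a party with $A_p=\emptyset$ outputs $0$. All parties then take part in Algorithm~\ref{alg:recover}, from which the alarmed parties obtain their outputs. Its parameters are
\[L=\Big\lceil\sqrt{n/\log n}\Big\rceil,\qquad T=\frac{n}{\gamma L}.\]

\begin{algorithm}[!htb]
\caption{Recovery for alarmed parties}\label{alg:recover}
\begin{algorithmic}[1]
\Require{Each party $q$ holds $v_q$ and $A_q$}
\Ensure{Each honest alarmed party outputs $v$}
\State{Each alarmed party $p$ draws independent uniform $\lambda^b_{p,q}\in[L]$ for all $q\in[n]$ and $b\in\{0,1\}$, and sends the \emph{request} $(\lambda^0_{p,q},\lambda^1_{p,q})$ to each $q$. The \emph{label} of this request is $\lambda^{v_q}_{p,q}$.}
\State{Each $q$ \emph{marks} each request it received independently with probability $\gamma$. A label $\ell\in[L]$ is \emph{light for $q$} if at most $T$ of its marked requests have label $\ell$.}
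\State{For each $\ell\in[L]$, each $q$ polls whether $\ell$ is light. The parties run an instance $\AEA_\ell$ of $\AEA$ in which the input of $q$ is $1$ if at least $2d/3$ of the answers were yes, and $0$ otherwise.}
\State{Each $q$ sets $z_q\gets\bot$. For $\ell=1,\ldots,L$ in turn, $q$ polls $z$ and replaces $z_q$ by the strict majority answer ($\bot$ if there is none); if now $z_q=\bot$ and $q$ output $1$ in $\AEA_\ell$, then $q$ sets $z_q\gets\ell$.}
\State{If $z_q\ne\bot$ and $z_q$ is light for $q$, then $q$ sends $v_q$ to every party whose request is unmarked and has label $z_q$.}
\State{An alarmed party $p$ \emph{accepts} $b$ if, for some $\ell\in[L]$, more than $n/(3L)$ parties $q$ with $\lambda^b_{p,q}=\ell$ sent it $b$ in Step 5. It outputs the accepted bit if there is exactly one, and $0$ otherwise.}
\end{algorithmic}
\end{algorithm}

We first show that many good parties settle on the same light label.

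\begin{lemma}\label{lem:label}
In every execution, when the honest parties send their messages in Step 5, there are a label $\ell^*$ and a set $G$ of at least $(1/3+\eps-4\gamma)n$ good parties such that $z_q=\ell^*$ and $\ell^*$ is light for $q$, for every $q\in G$.
\end{lemma}
\begin{proof}
Let $F$ be the set of parties corrupted by that time, let $H=[n]\setminus F$, and let $a_\ell$ be the value of $\AEA_\ell$.

Each party in $H$ received at most $n$ requests, so fewer than $n/T=\gamma L$ labels are not light for it. By averaging, some label $\ell$ fails to be light for fewer than $\gamma n$ parties of $H$. Then fewer than $(\alpha+\gamma)n$ parties can give an answer other than yes in the poll for $\ell$. Since $\alpha+2\gamma\le1/3$, Lemma~\ref{lem:sampler} shows that fewer than $\gamma n$ parties of $H$ have input $0$ in $\AEA_\ell$. Hence $a_\ell=1$.

Let $\ell^*$ be the least label with $a_{\ell^*}=1$, and let $Y$ be the set of parties in $H$ for which $\ell^*$ is light. Only parties in $Y\cup F$ can answer yes in the poll for $\ell^*$. If $|Y\cup F|<(2/3-\gamma)n$, then by Lemma~\ref{lem:sampler} fewer than $\gamma n$ parties of $H$ have input $1$, which would give $a_{\ell^*}=0$. Therefore
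\[|Y|\ge(2/3-\gamma-\alpha)n=(1/3+\eps-\gamma)n.\]

Define the \emph{correct state} after iteration $\ell$ of Step 4 to be $\bot$ if $\ell<\ell^*$ and $\ell^*$ otherwise. We claim that after each iteration, fewer than $2\gamma n$ parties of $H$ have an incorrect state $z_q$. This holds before the first iteration. If it holds before iteration $\ell$, then since $\alpha+3\gamma<1/2$, Lemma~\ref{lem:sampler} shows that fewer than $\gamma n$ parties of $H$ fail to obtain the previous correct state from their poll. Also, fewer than $\gamma n$ parties of $H$ have an output other than $a_\ell$ in $\AEA_\ell$. Every other party of $H$ ends the iteration in the correct state, which proves the claim.

We obtain $G$ by removing from $Y$ the fewer than $2\gamma n$ parties with $z_q\ne\ell^*$ and the fewer than $\gamma n$ parties with $v_q\ne v$.
\end{proof}

\begin{lemma}\label{lem:recover}
With high probability, every alarmed party that is never corrupted accepts $v$ and does not accept $1-v$.
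\end{lemma}
\begin{proof}
Fix a party $p$ that is honest and alarmed in Step 1, and stop the execution if $p$ is corrupted. Requests have a fixed length, so we may postpone drawing $\lambda^b_{p,q}$ until $q$ uses it or is corrupted.

\emph{The bit $v$.} With probability $1-e^{-\Omega(n)}$, at most $2\gamma n$ honest parties mark the request of $p$. An honest party that does not mark it makes no use of its contents before Step 5. Condition on the execution up to the moment at which the honest parties send in Step 5, apart from the values not yet drawn. This determines $\ell^*$ and $G$ in Lemma~\ref{lem:label}. At least $(1/3+\eps-6\gamma)n\ge(1/3+\eps/2)n$ parties $q\in G$ did not mark the request, and their values $\lambda^v_{p,q}$ are still independent and uniform. Each of them sends $v$ to $p$ if $\lambda^v_{p,q}=\ell^*$, and these messages cannot be removed. By a Chernoff bound, more than $n/(3L)$ of them do so, except with probability $e^{-\Omega(n/L)}$.

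\emph{The bit $1-v$.} A good party $q$ never uses $\lambda^{1-v}_{p,q}$. We therefore draw this value in Step 1 if $q$ is already bad, and otherwise when $q$ becomes bad. By the end of Step 5, at most $\beta n\le(1/3-\eps/2)n$ of these values have been drawn, each uniformly and independently of the past. Thus for every $\ell$, the number of bad parties $q$ with $\lambda^{1-v}_{p,q}=\ell$ is stochastically dominated by $\mathrm{Bin}(\lfloor\beta n\rfloor,1/L)$. It is at most $n/(3L)$ except with probability $e^{-\Omega(n/L)}$. Only bad parties send $1-v$, so $p$ does not accept $1-v$.

Since $n/L=\Theta(\sqrt{n\log n})$, a union bound over $p$ and $\ell$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:reduce}
Any $m$-alarm protocol gives a protocol that solves Byzantine agreement with high probability against $\alpha n$ adaptive corruptions. Outside the alarm protocol, the honest parties send $O(mn+n^{3/2}\sqrt{\log n})$ messages and $O(mn\log n+n^{3/2}\sqrt{\log n})$ bits in expectation.
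\end{lemma}
\begin{proof}
By Definition~\ref{def:alarm} and Lemma~\ref{lem:recover}, with high probability every party that is never corrupted outputs $v$. If these parties all have input $b$, then $v=b$ by Theorem~\ref{thm:ae}, applied with the final set of corrupted parties.

Step 1 costs at most $mn$ messages of $O(\log n)$ bits. The first run of $\AEA$ and Steps 3 and 4 cost $O(Ln\log n)$ bits in total. For Step 5, note that the marks are drawn after the requests have arrived. If an honest party holds at least $2T/\gamma$ requests with label $\ell$, then $\ell$ is light for it with probability at most $e^{-T/4}$. So except with probability $nLe^{-T/4}$, every honest party sends at most $2T/\gamma=O(n/L)$ one-bit messages in Step 5, and it never sends more than $n$. The lemma follows because $Ln\log n+n^2/L=O(n^{3/2}\sqrt{\log n})$.
\end{proof}

\subsection{An Alarm Protocol with Few Messages}
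For a sufficiently large constant $c_0$, let
\[r=\Big\lceil c_0\sqrt{n\log n}\Big\rceil,\qquad \pi=\frac{7r}{4n},\qquad \kappa=\frac{2r^2}{n}.\]
A \emph{profile} is a vector $u\in\{0,\frac1n,\frac2n,\ldots,1\}^n$ with $\|u\|_1\le r$. One should think of a profile as a set of about $r$ senders. We allow fractional entries so that the test in Algorithm~\ref{alg:profile} is a linear program.

\begin{algorithm}[!htb]
\caption{Alarms from published evidence}\label{alg:profile}
\begin{algorithmic}[1]
\Require{Each party $q$ holds $v_q$}
\Ensure{Each party $p$ holds a set $A_p\subseteq\{0,1\}$}
\For{$p=1,\ldots,n$ in turn}
\State{Each party $q$ tosses a fresh coin and, with probability $\pi$, sends $v_q$ to $p$.}
\State{For $b\in\{0,1\}$, let $S_b$ be the set of parties that sent $b$ to $p$. Let $\mathcal U_b$ be the set of $b$-profiles that $p$ received in earlier iterations, at most one from each party.}
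\State{Party $p$ puts $b$ in $A_p$ if there is a vector $w^b\in[0,1]^n$ supported on $S_b$ such that $\|w^b\|_1=r$ and $\ip{w^b}{u}\le\kappa$ for all $u\in\mathcal U_b$.}
\If{$A_p=\{0,1\}$}
\State{For each $b$, party $p$ rounds the entries of $w^b$ down to multiples of $1/n$ and sends the result to all parties as its $b$-profile.}
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:genuine}
In Algorithm~\ref{alg:profile}, with high probability $v\in A_p$ for every honest party $p$.
\end{lemma}
\begin{proof}
Condition on the execution up to the moment at which the coins of iteration $p$ are tossed. This fixes $\mathcal U_v$ and the set of good parties, which has size at least $2n/3$. Let $S$ be the set of good parties that send to $p$. It contains each good party independently with probability $\pi$, and $S\subseteq S_v$ whatever the adversary does afterwards.

We have $\E|S|\ge7r/6$, so $|S|\ge r$ except with probability $e^{-\Omega(r)}$. For each $u\in\mathcal U_v$, the inner product $\ip{\mathbf 1_S}{u}$ is a sum of independent random variables in $[0,1]$, with mean at most $\pi r=7\kappa/8$. So it is at most $\kappa$ except with probability $e^{-\Omega(\kappa)}$. When these events hold, $w^v=\frac{r}{|S|}\mathbf 1_S$ passes the test. Since $\kappa\ge2c_0^2\log n$, we can take a union bound over the at most $n^2$ pairs $(p,u)$.
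\end{proof}

\begin{lemma}\label{lem:johnson}
In every execution of Algorithm~\ref{alg:profile}, at most $2n/r$ parties send profiles while honest.
\end{lemma}
\begin{proof}
Let $u_1,\ldots,u_m$ be the $(1-v)$-profiles of these parties, in the order in which they are sent. Only bad parties send $1-v$, so all $u_i$ are supported on the final set of bad parties, which has size at most $n/3$. Rounding loses at most $1/n$ in each coordinate, so $\|u_i\|_1\ge r-1$. We also have $\|u_i\|_2^2\le\|u_i\|_1\le r$.

For $i<j$, the profile $u_i$ was delivered to the party that later sent $u_j$, even if its sender was corrupted in between. Rounding down cannot increase an inner product of nonnegative vectors, so $\ip{u_i}{u_j}\le\kappa$. By the Cauchy--Schwarz inequality,
\[m^2(r-1)^2\le\Big\|\sum_iu_i\Big\|_1^2\le\frac n3\,\Big\|\sum_iu_i\Big\|_2^2\le\frac n3\,(mr+m^2\kappa)=\frac{nmr}{3}+\frac23\,m^2r^2.\]
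For $r\ge12$ we have $(r-1)^2\ge5r^2/6$. Hence $m^2r^2/6\le nmr/3$, that is, $m\le2n/r$.
\end{proof}

\thmmsg*
\begin{proof}
Every alarmed party that is honest at the end of Algorithm~\ref{alg:profile} has sent its profiles. So by Lemmas~\ref{lem:genuine} and~\ref{lem:johnson}, Algorithm~\ref{alg:profile} is an $m$-alarm protocol with $m=2n/r$. In it, the honest parties send at most $\pi n^2+mn=O(nr+n^2/r)=O(n^{3/2}\sqrt{\log n})$ messages in expectation. The theorem follows from Lemma~\ref{lem:reduce}.
\end{proof}

\subsection{An Alarm Protocol with Few Bits}
We now remove the need to publish evidence. Let $\mu=\lfloor\sqrt n\rfloor$, and let $k=O(\log n)$ be the least integer such that
\begin{equation}\label{eq:k}
\Big(\frac{\beta}{1-\beta}\Big)^k\le\frac{\mu}{100n}.
\end{equation}
Set
\[\sigma=(1-\beta)^k,\qquad M=\Big\lceil\frac{16n^2}{\sigma\mu}\Big\rceil,\qquad\tau=\frac{4n}{\mu}.\]
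A \emph{team} consists of a sequence of $k$ \emph{members}, not necessarily distinct, and a \emph{menu}, which is a set of $\mu$ parties. The first member is the \emph{leader}.

\begin{lemma}\label{lem:teams}
There is a list of $M$ teams such that for every $B\subseteq[n]$ with $|B|\le\beta n$:
\begin{enumerate}
\item every party is on the menus of at least $8n$ teams that have no member in $B$, and
\item fewer than $\mu$ parties are on the menus of $\tau$ or more teams whose members all lie in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all members and all menus independently and uniformly.

For the first property, fix $B$ and a party $p$. The number of teams that avoid $B$ and have $p$ on their menu is binomial with mean at least $M\sigma\mu/n\ge16n$. It is less than $8n$ with probability at most $e^{-2n}$, and there are at most $n2^n$ pairs $(B,p)$.

For the second property, fix $B$ and a set $X$ of $\mu$ parties. Let $Q$ be the sum of $|\text{menu}\cap X|$ over the teams whose members all lie in $B$. If every party of $X$ is on $\tau$ or more of these menus, then $Q\ge\mu\tau=4n$. Comparing sampling without replacement to sampling with replacement~\cite[Theorem 4]{Hoe63} and using $\mu^2\le n$, a single menu satisfies
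\[\E\,e^{|\text{menu}\cap X|}\le\Big(1+\frac{(e-1)\mu}{n}\Big)^{\mu}\le e^{e-1}<6.\]
Hence $\E\,e^Q\le(1+5\beta^k)^M\le e^{5\beta^kM}$. Since $M\le17n^2/(\sigma\mu)$, inequality~\eqref{eq:k} gives $5\beta^kM\le n$. By Markov's inequality $\Pr[Q\ge4n]\le e^{-3n}$, and there are at most $4^n$ pairs $(B,X)$.

The total failure probability is at most $n2^ne^{-2n}+4^ne^{-3n}<1$.
\end{proof}

\begin{algorithm}[!htb]
\caption{Alarms from teams}\label{alg:teams}
\begin{algorithmic}[1]
\Require{Each party $q$ holds $v_q$ and the list of teams from Lemma~\ref{lem:teams}}
\Ensure{Each party $p$ holds a set $A_p\subseteq\{0,1\}$}
\State{The leader of each team draws a uniform \emph{target} from the team's menu, independently for each team, and sends its name to the other members.}
\State{Each party $q$ sends $v_q$ to every party that was named as the target of one of its teams.}
\State{Party $p$ puts $b$ in $A_p$ if at least $\tau$ teams have $p$ on their menu and consist entirely of parties that sent $b$ to $p$ in Step 2.}
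\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:teamalarm}
Algorithm~\ref{alg:teams} is a $\mu$-alarm protocol in which the honest parties send $O(Mk\log n)$ bits.
\end{lemma}
\begin{proof}
For each team, the honest parties send at most $k$ names and $k$ bits, which gives the cost.

The senders, receivers and lengths of the honest messages in Step 1 do not depend on the targets. So we may postpone drawing the target of a team until one of its members is corrupted or the honest parties send in Step 2. Condition on the execution up to the latter moment, and let $B$ be the set of bad parties at that time. The targets of the teams that avoid $B$ are still independent and uniform. By Lemma~\ref{lem:teams}, a given party $p$ is on the menus of at least $8n$ such teams, so the expected number of them with target $p$ is at least $8n/\mu=2\tau$. Except with probability $e^{-\tau/4}\le e^{-\sqrt n}$, there are at least $\tau$ of them. All their members send $v$ to $p$, and so $v\in A_p$. A union bound over $p$ gives the first condition of Definition~\ref{def:alarm}.

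For the second condition, let $B'$ be the set of bad parties at the end of the algorithm. If $1-v\in A_p$ for an honest $p$, then $p$ is on the menus of at least $\tau$ teams whose members all lie in $B'$. By Lemma~\ref{lem:teams}, there are fewer than $\mu$ such parties.
\end{proof}

\thmbits*
\begin{proof}
By the definition of $\rho$ and the minimality of $k$,
\[\frac1\sigma=\Big(\frac{1-\beta}{\beta}\Big)^{k\rho(\beta)}\le\Big(\frac{1-\beta}{\beta}\cdot\frac{100n}{\mu}\Big)^{\rho(\beta)}=O\big(n^{\rho(\beta)/2}\big).\]
Hence $M=O(n^{3/2+\rho(\beta)/2})$. By Lemmas~\ref{lem:reduce} and~\ref{lem:teamalarm}, the bit complexity is $O(n^{3/2+\rho(\beta)/2}\log^2n)$. Since $\rho$ is continuous and $\beta=\alpha+\gamma$, we can choose $\gamma$ small enough that $\rho(\beta)\le\rho(\alpha)+\eta$, and the theorem follows.
\end{proof}

\section{Lower Bound}\label{sec:lb}
In this section, we prove Theorem~\ref{thm:lb}. Fix a protocol with error $\delta$ and message complexity $C$. We define one random experiment and then show that four different adversaries can realize it, or a part of it.

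\subsection{An Experiment with Two Executions}
Let $s=\lfloor t/2\rfloor$ and $x=\lceil\sqrt t\rceil$. Since $t\ge16$, we have
\begin{equation}\label{eq:params}
\sqrt t\le x\le\tfrac54\sqrt t\le\tfrac{15}{32}\,t\le s.
\end{equation}
Let $Z=[s]$. Choose a uniformly random set $V\subseteq Z$ of $x$ \emph{victims}, and a uniformly random $p\in V$. We run two systems in lockstep, in which all copies of parties have independent coins.
\begin{itemize}
\item \textbf{System 1} has a copy $q^1$, with input $1$, of each party $q\notin Z$. These copies run the protocol with each other and receive nothing from $Z$.
\item \textbf{System 0} has a copy $q^0$, with input $0$, of every party $q\in[n]$. These copies run the protocol with each other, with one change. If in some round $q^1$ addresses a message to a victim $u\in V$ and $q^0$ sends nothing to $u$, then $u^0$ receives the message of $q^1$ on its link from $q$.
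\end{itemize}
System 1 does not depend on $V$ or on System 0, and neither system depends on the choice of $p$ within $V$. Define
\begin{align*}
W&=\{q\notin Z: q^1\text{ ever addresses a message to a victim}\},\\
N&=\{q\notin Z: q^0\text{ ever sends to }p\text{, or }p^0\text{ ever sends to }q\}.
\end{align*}
Let $\mathcal E$ be the event that $|W|\le t$. Let $\mathcal O_0$ be the event that $p^0$ outputs $0$, and let $\mathcal O_1$ be the event that all copies in System 1 output $1$.

\subsection{Realizing the Experiment}
In the following proofs, an adversary that is about to exceed $t$ corruptions gives up: it corrupts nobody else and sends nothing more. We couple each execution with the experiment by giving corresponding parties and copies the same coins.

\begin{lemma}\label{lem:lb1}
$\Pr[\neg\mathcal O_1]\le\delta$ and $\Pr[\neg\mathcal E]\le\frac{Cx}{st}$.
\end{lemma}
\begin{proof}
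System 1 is an execution in which all inputs are $1$ and the adversary corrupts $Z$ and keeps it silent. This gives the first claim, and it shows that at most $C$ messages are addressed to $Z$ in expectation. Since $V$ is independent of System 1, we have $\E|W|\le Cx/s$. The second claim follows from Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:lb2}
$\Pr[\mathcal E\wedge\neg\mathcal O_0]\le\delta$ and $\Pr[\mathcal E\wedge|N|>t/2]\le\frac{4C}{xt}$.
\end{lemma}
\begin{proof}
Let $K$ be the number of messages sent by the copies $q^0$ with $q\notin V$, and let $K'$ be the number sent by the copies $u^0$ with $u\in V$. We consider two executions. In both, all inputs are $0$, the real parties play System 0, and the adversary simulates System 1.

In the first execution, the adversary corrupts $V$. It runs the copy $u^0$ of each victim and feeds it the messages from System 1 that the experiment prescribes. This reproduces the experiment exactly, and the parties outside $V$ are honest. Hence $\E K\le C$.

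In the second execution, the victims are honest. The adversary corrupts a party $q\notin Z$ just before the first round in which $q^1$ addresses a message to a victim. It continues to run $q^0$ and to send its messages, and it places the messages from $q^1$ to victims on the links that $q^0$ leaves unused. The parties it needs to corrupt are exactly those of $W$, so it reproduces the experiment whenever $\mathcal E$ holds. The victims are never corrupted. Hence $\E[K'\cdot\mathbf 1_{\mathcal E}]\le C$, and since all inputs are $0$, also $\Pr[\mathcal E\wedge\neg\mathcal O_0]\le\delta$.

Finally, condition on $V$ and on both systems. The sum of $|N|$ over the $x$ equally likely choices of $p$ is at most $K+K'$. Therefore $\E[|N|\cdot\mathbf 1_{\mathcal E}]\le2C/x$, and Markov's inequality gives the second claim.
\end{proof}

The last adversary exchanges the roles of the two systems. This is the only place where we use the fact that the traffic is visible.

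\begin{lemma}\label{lem:lb3}
$\Pr[\mathcal O_0\wedge\mathcal O_1\wedge|N|\le t/2]\le\delta$.
\end{lemma}
\begin{proof}
Give input $0$ to the parties in $Z$ and input $1$ to all others. The real party $p$ plays $p^0$, and each real party $q\notin Z$ plays $q^1$. The adversary chooses $V$ and $p$, corrupts $Z\setminus\{p\}$, and simulates $q^0$ for every $q\ne p$. It follows four rules.
\begin{enumerate}
\item A party $u\in Z\setminus\{p\}$ sends to $p$ whatever $u^0$ sends to $p$, and it sends nothing else. The messages that $u$ receives from $p$ are passed to $u^0$. If $u$ is a victim, then the messages that it receives from outside $Z$ are passed to $u^0$ as the experiment prescribes.
\item At the start of each round, the adversary computes the messages that the simulated copies send in that round. It corrupts every $q\notin Z$ such that $q^0$ is about to send to $p$.
\item When the adversary sees that $p$ has sent a message to some $q\notin Z$, it corrupts $q$ if it has not already done so. It passes the message to $q^0$ and withholds it from $q^1$.
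\item For each corrupted $q\notin Z$, the adversary continues to run $q^1$ and to send its messages, except that the link from $q$ to $p$ carries the message of $q^0$ in every round in which there is one.
\end{enumerate}

We check by induction on the rounds that this reproduces the experiment until the adversary gives up. By Rules 1 and 3, the copies in System 1 receive nothing from $Z$, and by Rule 4 they receive all messages from each other. By Rules 1 and 3, the adversary obtains every message of $p^0$ and every message from System 1 to another victim. So it can give the simulated copies their correct incoming messages, and Rule 2 can be carried out in the next round.

It remains to consider the messages that reach $p$. Those from $Z$ are correct by Rule 1. Let $q\notin Z$. If $q^0$ sends to $p$ in the current round, then $q$ was corrupted before it could send, and $p$ receives the message of $q^0$. Otherwise $p$ receives the message of $q^1$, if there is one, whether or not $q$ is corrupted. Both cases agree with the experiment, and no message is removed.

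The parties that the adversary needs to corrupt are exactly those of $(Z\setminus\{p\})\cup N$. If $|N|\le t/2$, then there are at most $t$ of them, and the adversary never gives up. In that case $p$ remains honest, and since $n\ge t+2$, so does some party outside $Z$. If $\mathcal O_0$ and $\mathcal O_1$ also hold, then these two parties output different bits. This has probability at most $\delta$.
\end{proof}

\thmlb*
\begin{proof}
The five events bounded in Lemmas~\ref{lem:lb1}, \ref{lem:lb2} and~\ref{lem:lb3} cover all outcomes of the experiment. Together with~\eqref{eq:params}, this gives
\[1\le3\delta+\frac{Cx}{st}+\frac{4C}{xt}\le3\delta+\frac{8}{3}\cdot\frac{C}{t^{3/2}}+\frac{4C}{t^{3/2}}\le3\delta+\frac{7C}{t^{3/2}}.\qedhere\]
\end{proof}

\begin{remark}
Each of the four adversaries runs at most $2n$ copies of the parties' code and needs only the current state of a party that it corrupts. Hence Theorem~\ref{thm:lb} also holds for efficient protocols that are secure only against efficient adversaries, and for protocols with erasures. If there is a common reference string, then we give the same string to both systems and the proof is unchanged.
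\end{remark}

\begin{thebibliography}{BCDH18}
\small
\bibitem[ABJ+22]{ABJ22} M.~Ajtai, V.~Braverman, T.~S.~Jayram, S.~Silwal, A.~Sun, D.~P.~Woodruff, and S.~Zhou. The white-box adversarial data stream model. In \emph{PODS}, 2022.
\bibitem[ACD+19]{ACD19} I.~Abraham, T.-H.~H.~Chan, D.~Dolev, K.~Nayak, R.~Pass, L.~Ren, and E.~Shi. Communication complexity of Byzantine agreement, revisited. In \emph{PODC}, 2019.
\bibitem[AS22]{AS22} I.~Abraham and G.~Stern. New Dolev--Reischuk lower bounds meet blockchain eclipse attacks. In \emph{OPODIS}, 2022.
\bibitem[BBCL23]{BBCL23} E.~Blum, E.~Boyle, R.~Cohen, and C.-D.~Liu-Zhang. Communication lower bounds for cryptographic broadcast protocols. In \emph{DISC}, 2023.
\bibitem[BCDH18]{BCDH18} E.~Boyle, R.~Cohen, D.~Data, and P.~Hub\'a\v{c}ek. Must the communication graph of MPC protocols be an expander? In \emph{CRYPTO}, 2018. Full version arXiv:2305.11428.
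\bibitem[BGH13]{BGH13} N.~Braud-Santoni, R.~Guerraoui, and F.~Huc. Fast Byzantine agreement. In \emph{PODC}, 2013.
\bibitem[BGP92]{BGP92} P.~Berman, J.~A.~Garay, and K.~J.~Perry. Bit optimal distributed consensus. In \emph{Computer Science: Research and Applications}, 1992.
\bibitem[BGW88]{BGW88} M.~Ben-Or, S.~Goldwasser, and A.~Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. In \emph{STOC}, 1988.
\bibitem[BKLL20]{BKLL20} E.~Blum, J.~Katz, C.-D.~Liu-Zhang, and J.~Loss. Asynchronous Byzantine agreement with subquadratic communication. In \emph{TCC}, 2020.
\bibitem[BY20]{BY20} O.~Ben-Eliezer and E.~Yogev. The adversarial robustness of sampling. In \emph{PODS}, 2020.
\bibitem[CCG+15]{CCG15} N.~Chandran, W.~Chongchitmate, J.~A.~Garay, S.~Goldwasser, R.~Ostrovsky, and V.~Zikas. The hidden graph model: Communication locality and optimal resiliency with adaptive faults. In \emph{ITCS}, 2015.
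\bibitem[CM19]{CM19} J.~Chen and S.~Micali. Algorand: A secure and efficient distributed ledger. \emph{Theoretical Computer Science}, 777, 2019.
\bibitem[CW92]{CW92} B.~A.~Coan and J.~L.~Welch. Modular construction of a Byzantine agreement protocol with optimal message bit complexity. \emph{Information and Computation}, 97(1), 1992.
\bibitem[DLR26]{DLR26} C.~Ducros, J.~Loss, and M.~Rambaud. Strong efficiency lower bounds for Byzantine agreement. Cryptology ePrint Archive, Paper 2026/479.
\bibitem[DPPU88]{DPPU88} C.~Dwork, D.~Peleg, N.~Pippenger, and E.~Upfal. Fault tolerance in networks of bounded degree. \emph{SIAM Journal on Computing}, 17(5), 1988.
\bibitem[DR85]{DR85} D.~Dolev and R.~Reischuk. Bounds on information exchange for Byzantine agreement. \emph{Journal of the ACM}, 32(1), 1985.
\bibitem[FLM86]{FLM86} M.~J.~Fischer, N.~A.~Lynch, and M.~Merritt. Easy impossibility proofs for distributed consensus problems. \emph{Distributed Computing}, 1(1), 1986.
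\bibitem[GK24]{GK24} Y.~Gelles and I.~Komargodski. Optimal load-balanced scalable distributed agreement. In \emph{STOC}, 2024.
\bibitem[HKK08]{HKK08} D.~Holtby, B.~M.~Kapron, and V.~King. Lower bound for scalable Byzantine agreement. \emph{Distributed Computing}, 21(4), 2008.
\bibitem[Hoe63]{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 58, 1963.
\bibitem[Joh62]{Joh62} S.~M.~Johnson. A new upper bound for error-correcting codes. \emph{IRE Transactions on Information Theory}, 8(3), 1962.
\bibitem[KS11]{KS11} V.~King and J.~Saia. Breaking the $O(n^2)$ bit barrier: Scalable Byzantine agreement with an adaptive adversary. \emph{Journal of the ACM}, 58(4), 2011.
\bibitem[Lew26]{Lew26} A.~Lewis-Pye. Reaching univalency with subquadratic communication. arXiv:2602.05356, 2026.
\bibitem[PSL80]{PSL80} M.~Pease, R.~Shostak, and L.~Lamport. Reaching agreement in the presence of faults. \emph{Journal of the ACM}, 27(2), 1980.
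\bibitem[Ram23]{Ram23} M.~Rambaud. Adaptively secure consensus with linear complexity and constant round under honest majority in the bare PKI model, and separation bounds from the idealized message-authentication model. Cryptology ePrint Archive, Paper 2023/1757.
\end{thebibliography}
\end{document}
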